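\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbf p}
\newcommand{\q}{\mathbf q}
\newcommand{\vv}{\mathbf v}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\vre}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Uniform and differentiable dimension estimates]{Uniform and differentiable dimension estimates for badly approximable systems of linear forms}
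\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff codimension of the set of $m\times n$ matrices with approximation constant at least $c$ is known to be asymptotic to $\theta c$ as $c\to0$, with an explicit $\theta$. We show that this relation can be differentiated in $c$ if and only if $m+n\ge3$, and that near $c=0$ the dimension has almost $\max(m,n)$ derivatives. For supremum or Euclidean norms, if finitely many exceptional approximations are allowed, the first order estimates are uniform in $m$ and $n$. They hold whenever $\theta c$ is below an absolute constant, and their relative error decays exponentially in $m+n$. One consequence is a bound of Minkowski--Hlawka type for Diophantine approximation constants.
\end{abstract}

\maketitle

\section{Introduction}

Fix positive integers $m,n$ and put $d=m+n$. We view a real $m\times n$ matrix as a system of $m$ linear forms in $n$ variables. Choose norms on $\R^m$ and $\R^n$, and let $\omega,\omega'$ be the volumes of their unit balls.

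\begin{defn}
For $c\ge0$, let $\Bad_{m,n}(c)$ be the set of matrices $A$ such that
$$\|A\q-\p\|^m\|\q\|^n\ge c\quad\text{for all }(\p,\q)\in\Z^m\times(\Z^n\smallsetminus\{0\}).$$
Let $\Bad^*_{m,n}(c)$ be the set of $A$ for which this holds with finitely many exceptions.
\end{defn}

We write $\dim$ for Hausdorff dimension and $\codim=mn-\dim$. By a theorem of Schmidt \cite{S2}, $\codim\Bad_{m,n}(c)\to0$ as $c\to0$. For $m=n=1$, Kurzweil \cite{Ku} showed that the codimension has order $c$, and Hensley \cite{H} found the first two terms of its expansion. In general, Broderick and Kleinbock \cite{BK} proved that for small $c$
\begin{equation}\label{BK}
k_2\frac{c}{\log(1/c)}\le\codim\Bad_{m,n}(c)\le k_1\frac{c^{1/p}}{\log(1/c)},
\end{equation}
where $k_1,k_2,p$ depend on $m,n$. They conjectured that the true behavior is linear. Simmons \cite{Si}, working with the sets $\Bad^*_{m,n}(c)$, confirmed this:
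\begin{equation}\label{simmons}
\codim\Bad^*_{m,n}(c)=\theta c+o(c),\qquad \theta=\frac{\omega\omega'}{2\zeta(d)}\cdot\frac{mn}{d}.
\end{equation}
He also asked whether the dimension is continuous in $c$, as Moreira \cite{M} had proved for $m=n=1$.

Formula \eqref{simmons} does not compare nearby values of $c$. Nor does it say how small $c$ must be in terms of $m$ and $n$. We address both points. Put
$$D(x)=\codim\Bad^*_{m,n}(x/\theta).$$

\begin{thm}\label{main}
Let $m+n\ge3$. There are $\kappa,C>0$ such that $D$ is continuously differentiable on $[0,\kappa]$ and satisfies there
$$|D'(x)-1|\le\begin{cases}Ce^{-\kappa(m+n)}\,x&\text{if }\max(m,n)\ge3,\\ Cx\log^2(1/x)&\text{if }\max(m,n)=2.\end{cases}$$
If each of the two norms is the supremum or the Euclidean norm, then $\kappa$ and $C$ are absolute constants.
\end{thm}

\begin{thm}\label{smooth}
Let $m,n$ be arbitrary. There are $\kappa,C>0$, absolute for the norms just named, such that for $0<x\le\kappa$ the function $D$ belongs to the H\"older class $C^s([0,x])$ for every
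$$0<s<(1-Cx)\max(m,n).$$
Moreover, $\codim\Bad_{m,n}(c)=D(\theta c)$ for all $c$ below a positive constant depending on $m,n$ and the norms.
\end{thm}

Thus for $\max(m,n)\ge3$ and all $0\le c'<c\le\kappa/\theta$ we have
\begin{equation}\label{increment}
\dim\Bad^*_{m,n}(c')-\dim\Bad^*_{m,n}(c)=\theta(c-c')\big(1+O(e^{-\kappa(m+n)}\theta c)\big),
\end{equation}
and the same holds for $\Bad_{m,n}$ when $c$ is small. Already the case $c'=0$ sharpens \eqref{BK} and \eqref{simmons}. For small $c$ we also obtain a positive answer to Simmons' question. In contrast, the analogous dimension function for an expanding circle map is locally constant almost everywhere \cite{U}.

The uniform range in \eqref{increment} requires the starred sets. Indeed, for Euclidean norms and $m=1$ one has $\kappa/\theta\to\infty$ as $n\to\infty$, while $\Bad_{1,n}(c)$ is empty for $c>1/2$. The hypothesis $m+n\ge3$ is also necessary.

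\begin{thm}\label{one}
Let $m=n=1$, both norms being the absolute value. For every large integer $t$ and every $\alpha>\dim\Bad_{1,1}(1/t)$,
$$\limsup_{c\uparrow1/t}\frac{\dim\Bad_{1,1}(c)-\dim\Bad_{1,1}(1/t)}{(1/t-c)^\alpha}=\infty.$$
In particular, the dimension is not differentiable at $c=1/t$.
\end{thm}

We will have $D(\kappa)<1$, so that $\Bad^*_{m,n}(\kappa/\theta)$ is nonempty. This gives the following.

\begin{cor}
For supremum or Euclidean norms and all $m,n$, there is a matrix $A$ with
$$\liminf_{\|\q\|\to\infty}\ \min_{\p}\|A\q-\p\|^m\|\q\|^n\ge\frac{\kappa}{\omega\omega'\min(m,n)},$$
where $\kappa>0$ is absolute. In particular, the simultaneous approximation constant of $\R^m$ in the supremum norm is at least $\kappa2^{-m-1}$.
\end{cor}

For $\min(m,n)=1$ this is, up to an absolute factor, the Minkowski--Hlawka bound for the product of the two balls. The classical lower bounds \cite{Ca,Dav} instead come from number fields of degree $d$, and involve their discriminants.

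Like the upper dimension bound of \cite{BK}, our proofs take place on the space $X=G/\SL_d(\Z)$ of unimodular lattices, where $G=\SL_d(\R)$. Let $\mu$ be its Haar probability measure, and put
$$u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix},\qquad g_t=\diag(e^{nt/d}I_m,e^{-mt/d}I_n),$$
so that $g_tu_Ag_{-t}=u_{e^tA}$. With $\varrho=c^{1/d}$, let
$$Q_T(c)=\{(\p,\q)\in\R^d:\ \|\p\|<\varrho,\ \|\q\|<\varrho e^{mT/d},\ \|\p\|^m\|\q\|^n<c\}.$$
This is the union of the sets $g_{-t}Q_0(c)$ over $0\le t\le T$. Let $K_c$ be the compact set of lattices with no nonzero vector in $Q_0(c)$, and set
$$M_T(c)=\mu\{\Lambda:g_t\Lambda\in K_c\text{ for }0\le t\le T\}=\mu\{\Lambda:\Lambda\cap Q_T(c)=\{0\}\}.$$

In \S\ref{escape} we show that $M_T(c)$ is a pure exponential up to an exponentially smaller error. We use only one copy of $\SL_2(\R)$ in $G$, which makes the constants independent of $d$. The treatment of a hole as a spectral perturbation follows \cite{KL,FP}, and the operator renewal equation follows \cite{Sa}. In \S\ref{dimension} we identify the exponent with the codimension. In \S\ref{derivative} we use Cayley's determinant identity to show that derivatives of $M_T$ grow only polynomially in $T$; Theorems \ref{main} and \ref{smooth} then follow by interpolation. Theorem \ref{one} is proved in \S\ref{onedim}.

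We leave two questions open. One is the exact smoothness of $D$ when $m+n\ge3$. The other is whether $D(x)$ stays close to $x$ for all $x\le\kappa\min(m,n)$. This is the natural range in which $X\smallsetminus K_c$ has small measure, and we reach it only when $\min(m,n)$ is bounded.

\section{Escape rate estimates}\label{escape}

\subsection{Escape through a small hole}
Let $S\cong\SL_2(\R)$ be the subgroup of $G$ acting on the coordinates $(p_1,q_1)$. Let $u(s)$ and $\bar u(s)$ be its upper and lower unipotent elements. In this subsection all implied constants are absolute.

\begin{prop}\label{gap}
There are absolute constants $\tau\ge1$, $\vre>0$ and a probability measure $\sigma$ on $[-2,2]$ with the following property. Let $\chi:X\to\{0,1\}$ be a Borel function such that
\begin{equation}\label{hole}
\|1-\chi\|_1\le\vre,\qquad\|\chi\circ g-\chi\|_1\le\vre|s|\quad\text{for }g=u(s),\bar u(s),\ s\in\R.
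\end{equation}
Put $F_k(\Lambda)=\int\prod_{0\le j<k}\chi(g_{j\tau}u(s)\Lambda)\,d\sigma(s)$. Then there are $\lambda\in[3/4,1]$ and $h\in L^1(X)$ with $\frac12\le\mu(h)\le2$ such that
$$\|F_k-\lambda^kh\|_1\ll2^{-k}.$$
\end{prop}

The proof needs two lemmas. Write $N=e^\tau$; we will choose $N$ large and then $\vre$ small. Fix an even smooth probability density $\varphi$ supported in $[-1,1]$, and define
$$Pf(\Lambda)=\int f(g_\tau u(s)\Lambda)\varphi(s)\,ds,\qquad\Pi f=\mu(f)\cdot 1.$$
Let $\pi(g)f=f\circ g^{-1}$ and $\pi_s=\pi(u(s))$. Let $\sX,\sY,\sZ$ be the generators of $u(s)$, $\bar u(s)$, $\diag(e^s,e^{-s})$ in this representation. They satisfy $[\sX,\sY]=\sZ$, $[\sZ,\sX]=2\sX$, $[\sZ,\sY]=-2\sY$. Let $W\subset L^2(X)$ be the Sobolev space with norm
$$\|f\|_W^2=\|f\|_2^2+\|\sX f\|_2^2+\|\sY f\|_2^2+\|\sZ f\|_2^2.$$
Difference quotients show that $\||f|\|_W\le\|f\|_W$. We call $f$ \emph{$b$-Lipschitz} if $|f(g\Lambda)-f(\Lambda)|\le b\dist(g,e)$ for $g\in S$, with respect to a fixed right-invariant metric on $S$. Multiplication by such an $f$ has norm $O(b+\|f\|_\infty)$ on $W$.

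The representation of $S$ on functions of mean zero is tempered. For $d=2$ this is the absence of exceptional spectrum for $\SL_2(\Z)$. For $d\ge3$ it follows by restriction to $S\ltimes\R^2\subset G$, since $\R^2$ has no invariant vectors \cite[Chapter V]{HT}. By \cite{CHH}, matrix coefficients of unit $\mathrm{SO}(2)$-eigenvectors are therefore bounded by the Harish-Chandra function. Summing over the eigencomponents of $f$ gives
\begin{equation}\label{mixing}
|\langle\pi_sf,f\rangle|\ll(1+|s|)^{-1/2}\|f\|_W^2\qquad\text{if }\mu(f)=0.
\end{equation}

The first lemma is an elementary relative of Tsujii's theorem on contact flows \cite{T}.

\begin{lem}\label{sobolev}
For large $N$, the norm of $P-\Pi$ on $W$ is at most $N^{-1/9}$.
\end{lem}

\begin{proof}
It suffices to consider a real $S$-smooth vector $f$ with $\mu(f)=0$ and $\|f\|_W=1$. For a fixed real $\psi\in C_c^\infty(\R)$ let $A_\psi=\int\pi_{Ns}\psi(s)\,ds$. By \eqref{mixing},
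\begin{equation}\label{average}
\|A_\psi f\|_2\ll N^{-1/4}.
\end{equation}
We have $P=\pi(g_{-\tau})A_\varphi$. Each of $\sX Pf,\sY Pf,\sZ Pf$ has the form
$$\pi(g_{-\tau})\big(NA_{\psi_1}\sX f+A_{\psi_2}\sZ f+N^{-1}A_{\psi_3}\sY f\big),$$
where the $\psi_i$ are fixed polynomial multiples of $\varphi$. Since $NA_\psi\sX f=-A_{\psi'}f$, only the middle term needs attention.

We use $\pi_s\sY=(\sY+s\sZ-s^2\sX)\pi_s$ and $\sZ\pi_s=\pi_s(\sZ+2s\sX)$. These give
$$\langle\pi_s\sY f,\sZ f\rangle=\langle\sY\pi_sf,\sZ f\rangle+s\langle\pi_s\sZ f,\sZ f\rangle+s^2\langle\pi_s\sX f,\sZ f\rangle.$$
The left side is $O(1)$. The generators are skew-adjoint, so
$$\langle\sY\pi_sf,\sZ f\rangle=\langle\sZ\pi_sf,\sY f\rangle-2\langle\pi_sf,\sY f\rangle=2s\langle\pi_s\sX f,\sY f\rangle+O(1).$$
Consequently
$$\langle\pi_s\sZ f,\sZ f\rangle=-s\frac d{ds}\langle\pi_sf,\sZ f\rangle-2\frac d{ds}\langle\pi_sf,\sY f\rangle+O\Big(\frac1{1+|s|}\Big),$$
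the case $|s|\le1$ being trivial. Let $w(s)=\int\psi(s+t)\psi(t)\,dt$. Integration by parts and \eqref{average} yield
$$\|A_\psi\sZ f\|_2^2=\int\langle\pi_{Ns}\sZ f,\sZ f\rangle w(s)\,ds=\langle A_{(sw)'}f,\sZ f\rangle+O\Big(\frac{\log N}N\Big)\ll N^{-1/4}.$$
Hence $\|Pf\|_W\ll N^{-1/8}$.
\end{proof}

Let $s_0,s_1,\dots$ be independent with density $\varphi$. Set $\Lambda_0=\Lambda$ and $\Lambda_{j+1}=g_\tau u(s_j)\Lambda_j$, and write $\E_\Lambda$ for expectation. Put $\sigma_{j,k}=\sum_{0\le i<k}N^{-i}s_{j+i}$ for $k\le\infty$, and let $\sigma$ be the law of $\sigma_{0,\infty}$. Then
$$g_{j\tau}u(\sigma_{0,\infty})\Lambda=u(\sigma_{j,\infty})\Lambda_j.$$
For $k\ge1$ let $\chi_k$ be the convolution of $\chi$ with a standard mollifier on $S$ at scale $N^{-k}$. It takes values in $[0,1]$ and is $O(N^k)$-Lipschitz. Put $\chi_0=1$, $\chi_\infty=\chi$, and
$$\chi_{j,k}=\chi_k(u(\sigma_{j,k})\Lambda_j),\qquad\delta_{j,k}=\chi_{j,k}-\chi_{j,k-1}.$$
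Thus $F_k(\Lambda)=\E_\Lambda\prod_{j<k}\chi_{j,\infty}$.

An element of $S$ within distance $\eta\le1$ of $e$ is a product of $O(1)$ elements $u(s),\bar u(s)$ with $|s|\ll\eta^{1/2}$. So \eqref{hole} implies
\begin{equation}\label{approx}
\int\E_\Lambda|\chi_{j,k}-\chi_{j,\infty}|\,d\mu(\Lambda)\ll\vre N^{-k/2}.
\end{equation}
The next lemma turns this mean estimate into a pointwise one. The weight it constructs plays the role of the height functions of \cite{EMM}.

\begin{lem}\label{weight}
For large $N$ and small $\vre$ there is $V:X\to[1,\infty]$ with $\mu(V)\le2$, $PV\le3V$, and
$$\E_\Lambda\big[|\delta_{0,k}|V(\Lambda_k)\big]\le3N^{-k/200}V(\Lambda)\qquad(k\ge1).$$
\end{lem}

\begin{proof}
Define $\psi_{k,0}(\Lambda)=\E_\Lambda|\delta_{0,k}|$ and $\psi_{k,i+1}=|(P-\Pi)\psi_{k,i}|$. The function $\psi_{k,0}$ is at most $1$ and is $O(N^k)$-Lipschitz. By \eqref{approx} and Lemma \ref{sobolev},
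$$\|\psi_{k,i}\|_2\ll\min\big(\vre^{1/2}N^{(1-k)/4},\,N^{k-i/9}\big)\le(\vre^2N)^{9/40}N^{-k/8-i/90}.$$
Hence, for small $\vre$, the function
$$U=1+\sum_{k\ge1,\,i\ge0}N^{k/10+i/100}\psi_{k,i}$$
has $\mu(U)\le2$. From $P\psi_{k,i}\le\mu(\psi_{k,i})+\psi_{k,i+1}$ we get $PU\le2+N^{-1/100}U$, and so $P^kU\le4+N^{-k/100}U$. Take $V=\sqrt U$. Then $P^kV\le2+N^{-k/200}V$. This gives $PV\le3V$, and it gives the last assertion when $V(\Lambda)\ge N^{k/200}$. Otherwise $P^kU(\Lambda)\le5$, and the Cauchy--Schwarz inequality bounds the expectation by $(5\psi_{k,0}(\Lambda))^{1/2}\le\sqrt5N^{-k/20}V(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
For $\ell\ge k\ge1$, a \emph{chain of type $(\ell,k)$} is a sequence of integers $1\le b_0\le\dots\le b_{k-1}=\ell$ with $b_j>j+1$ for $j<k-1$. There are at most $4^\ell$ such chains. Call $j$ a \emph{record} if $j=0$ or $b_j>b_{j-1}$. Attach to the chain the random variable
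$$\Psi=\prod_{j\text{ a record}}\delta_{j,b_j-j}\prod_{\text{other }j<k}\chi_{j,b_j-j}.$$
It depends only on $\Lambda,s_0,\dots,s_{\ell-1}$. Let $E_{\ell,k}f(\Lambda)$ be the sum of $\E_\Lambda[\Psi f(\Lambda_\ell)]$ over all chains of type $(\ell,k)$.

We first bound these operators. The intervals $[j,b_j)$, with $j$ a record, cover $[0,\ell)$. So some disjoint subfamily has total length at least $\ell/2$. Bound all other factors of $|\Psi|$ by $1$. Lemma \ref{weight} and the Markov property give
\begin{equation}\label{chain}
\E_\Lambda[|\Psi|V(\Lambda_\ell)]\le3^\ell N^{-\ell/400}V(\Lambda).
\end{equation}
Let $W_0=L^2(V^{-1}\mu)$. We have
$$|\E_\Lambda[\Psi f(\Lambda_\ell)]|^2\le\E_\Lambda[|\Psi|V(\Lambda_\ell)]\cdot P^\ell(|f|^2/V)(\Lambda),$$
and $P$ preserves $\mu$. Thus $\|E_{\ell,k}\|_{W_0}\le(8N^{-1/800})^\ell$. Likewise $\|P\|_{W_0}\le\sqrt3$. Also $\|f\|_1\le\sqrt2\|f\|_{W_0}$, so $\|\Pi\|_{W_0}\le\sqrt2$.

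For fixed $s_0,s_1,\dots$ we have $\Lambda_j=g_{j\tau}u(\sigma_{0,j})\Lambda$, and conjugation by $g_{j\tau}u(\sigma_{0,j})$ stretches $S$ by $O(N^j)$. So $\Psi$ is $O(\ell N^\ell)$-Lipschitz in $\Lambda$, and $\|E_{\ell,k}\|_W\le(CN)^\ell$ with $C$ absolute. Let $\cB=[W_0,W]_{1/2000}$ be the complex interpolation space. The interpolation inequality for operator norms \cite[Theorem 4.1.2]{BL} gives
\begin{equation}\label{small}
\|E_{\ell,k}\|_\cB\le(C'N^{-1/2000})^\ell,\qquad\|P-\Pi\|_\cB\ll N^{-1/18000}.
\end{equation}
Moreover $\|1\|_\cB\le1$ and $\|f\|_1\le\sqrt2\|f\|_\cB$.

Now expand $\prod_{j<k}\chi_{j,\infty}$ from left to right. Begin with $\chi_{0,\infty}=1+\sum_{b_0\ge1}\delta_{0,b_0}$, and leave the term $1$ as it is. In a term where $b_{j-1}>j$ has been chosen, substitute
$$\chi_{j,\infty}=\chi_{j,b_{j-1}-j}+\sum_{b_j>b_{j-1}}\delta_{j,b_j-j},$$
the first summand corresponding to $b_j=b_{j-1}$. Stop when $b_j=j+1$ or $j=k-1$. The expansion converges in $L^1$ by \eqref{approx} and \eqref{chain}. By the Markov property, for $k\ge1$,
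$$F_k=PF_{k-1}+\sum_{\ell=1}^kE_{\ell,\ell}F_{k-\ell}+\sum_{\ell>k}E_{\ell,k}1.$$
Hence $\mathcal F(z)=\sum_{k\ge0}F_kz^k$ satisfies $(I-z\Pi-R(z))\mathcal F(z)=r(z)$, where
$$R(z)=z(P-\Pi)+\sum_{\ell\ge1}z^\ell E_{\ell,\ell},\qquad r(z)=1+\sum_{\ell>k\ge1}z^kE_{\ell,k}1.$$
Let $\eta$ be a small absolute constant. By \eqref{small} we can fix $N$ so that $\|R(z)\|_\cB\le\eta$ and $\|r(z)-1\|_\cB\le\eta$ for $|z|\le3$. With $J(z)=(I-R(z))^{-1}$ we obtain
$$\mathcal F=Jr+\frac{z\,\mu(Jr)}{1-z\,\mu(J1)}\,J1.$$
The denominator is $1-z+O(\eta)$. By Rouch\'e's theorem it has exactly one zero in $|z|\le2$, which is simple; call it $1/\lambda$. Then $\lambda=1+O(\eta)$, and $\lambda$ is real by symmetry. On $|z|=2$ we have $\|\mathcal F\|_\cB\ll1$. The residue theorem gives $\|F_k-\lambda^kh\|_\cB\ll2^{-k}$ with $\|h-1\|_\cB\ll\eta$. Finally $\lambda\le1$, because $F_k\le1$.
\end{proof}

\subsection{The escape rate from $K_c$}
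We will use the mean value formula of Siegel and Rogers \cite{R}. For $1\le r<d$ and Borel $\Phi\ge0$,
\begin{equation}\label{rogers}
\int_X\sum_{\substack{\vv_1,\dots,\vv_r\in\Lambda\\ \text{linearly independent}}}\Phi(\vv_1,\dots,\vv_r)\,d\mu(\Lambda)=\int_{(\R^d)^r}\Phi.
\end{equation}
For $r=1$, restricting to primitive vectors divides the right side by $\zeta(d)$.

For a convex body $B$, let $|\partial_i1_B|$ be the total variation measure of the distributional derivative of $1_B$. Choose $L\ge1$ such that both unit balls satisfy, for all $i,j$,
\begin{equation}\label{L}
\int|x_j|\,d|\partial_i1_B|\le L\vol B,\qquad\int d|\partial_11_B|\cdot\int_B|x_1|\,dx\le L(\vol B)^2.
\end{equation}
For a cube one can plainly take $L=1$. For the Euclidean unit ball in $\R^k$, the measure $|\partial_i1_B|$ is $|x_i|$ times surface measure, and the surface area is $k\vol B$. So $L=1$ works again, by the Cauchy--Schwarz inequality. In this subsection and in \S\ref{derivative}, constants depend only on $L$ unless stated otherwise.

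Rescaling the norms changes neither \eqref{L} nor $D$. So we assume from now on that $\int d|\partial_11_B|=\vol B$ for both balls. Then, for $b>0$ and $f\ge0$,
\begin{equation}\label{shift}
\begin{gathered}
\vol\big((bB+se_1)\triangle bB\big)\le\frac{|s|}b\vol(bB),\\
\int|x_1|f(\|x\|)\,dx\le2L\int\|x\|f(\|x\|)\,dx.
\end{gathered}
\end{equation}
Direct integration gives
\begin{equation}\label{volume}
\vol Q_T(c)=2\zeta(d)\,\theta c\,\Big(T+\frac d{mn}\Big).
\end{equation}
For $k\ge1$ put
$$G_k(x)=M_{k\tau}(x/\theta),\qquad\Delta_k=\tau^{-1}\log(G_k/G_{k+1}),$$
with the convention $G_k(0)=1$.

\begin{cor}\label{rate}
There are $\kappa>0$ and a continuous function $\Delta:[0,2\kappa]\to[0,1/2]$ such that, with $\lambda=e^{-\tau\Delta(x)}\ge3/4$,
$$G_k(x)\asymp\lambda^k,\qquad|\Delta_k(x)-\Delta(x)|\ll(2\lambda)^{-k},\qquad\Delta(x)\ll x.$$
\end{cor}

\begin{proof}
Let $c=x/\theta$ and $Q=Q_\tau(c)$. Let $\chi$ be the indicator of $\{\Lambda:\Lambda\cap Q=\{0\}\}$. A nonempty section of $Q$ with $\q$ fixed is a ball whose radius depends only on $\|\q\|$ and is at least $e^{-\tau}\|\q\|$. The same holds with $\p$ and $\q$ exchanged. By \eqref{shift},
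$$\vol(gQ\triangle Q)\le2Le^\tau|s|\vol Q\qquad\text{for }g=u(s),\bar u(s).$$
So \eqref{rogers} and \eqref{volume} give \eqref{hole} when $\kappa$ is small. Proposition \ref{gap} now yields $G_k(x)=\mu(h)\lambda^k+O(2^{-k})$. As $G_k$ is nonincreasing in $k$, the first two estimates follow.

By \eqref{rogers} each $G_k$ is continuous, hence so is the uniform limit $\Delta$. Also $G_k(x)\ge1-\vol Q_{k\tau}(c)\ge1/2$ for some $k\asymp1/x$. For this $k$ we have $\lambda^k\gg1$, which gives $\Delta(x)\ll x$.
\end{proof}

\section{Dimension estimates}\label{dimension}

\begin{prop}\label{equal}
We have $D=\Delta$ on $[0,\kappa]$. For sufficiently small $c$, also $\codim\Bad_{m,n}(c)=\Delta(\theta c)$.
\end{prop}

In this section implied constants may depend on $m,n,c$ and the norms. For $T\le\infty$ put
$$\mathcal A_T(\Lambda,c)=\{A:g_tu_A\Lambda\in K_c\text{ for all real }t\in[0,T]\}.$$
Dani's correspondence \cite{Dan}, as in \cite[\S3]{BK}, says that $A\in\Bad^*_{m,n}(c)$ if and only if $g_tu_A\Z^d\in K_c$ for all large $t$. For small $c$ it also gives $\Bad_{m,n}(c)=\mathcal A_\infty(\Z^d,c)$.

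Let $G^-\subset G$ be the group of block lower triangular matrices. The map $(w,A)\mapsto wu_A\Lambda$, $w\in G^-$, is a local diffeomorphism to $X$. If $w$ is near $e$, so is $g_twg_{-t}$ for all $t\ge0$. Hence for $0<c'<c$ there is $\eta>0$ such that
\begin{equation}\label{stable}
\begin{gathered}
g_t\Lambda\in K_c\ \ (0\le t\le T),\quad w\in G^-,\quad\|w-e\|\le\eta,\quad\|A\|\le\eta e^{-T}\\
\Longrightarrow\quad g_twu_A\Lambda\in K_{c'}\ \ (0\le t\le T).
\end{gathered}
\end{equation}
The lower bounds rest on the following version of Furstenberg's microset argument \cite{F}.

\begin{lem}\label{micro}
Let $0<c'<c$ and $0<\beta<mn$. Suppose that $\mathcal A_T(\Lambda,c)\cap[0,1)^{mn}$ has volume at least $e^{-\beta T}$ for arbitrarily large $T$. Then $\codim\mathcal A_\infty(\Lambda,c')\le\beta$.
\end{lem}

\begin{proof}
Fix $0<s<mn-\beta$. For each such $T$, let $\nu_T$ be normalized Lebesgue measure on the set in question. Choose a dyadic cube $I\subset[0,1)^{mn}$ maximizing $\nu_T(I)/\mathrm{side}(I)^s$, and let its side be $e^{-t}$. The maximum is at least $1$, while $\nu_T(I)\le e^{\beta T-mnt}$. So $t\le\beta T/(mn-s)$, and $T-t\to\infty$.

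Pick $A_T\in I\cap\mathcal A_T(\Lambda,c)$ and put $\Lambda_T=g_tu_{A_T}\Lambda\in K_c$. Let $\nu_T'$ be the image of $\nu_T|_I/\nu_T(I)$ under $A\mapsto e^t(A-A_T)$. It is supported in $\mathcal A_{T-t}(\Lambda_T,c)\cap[-1,1]^{mn}$. By maximality it gives mass $O(r^s)$ to every ball of radius $r$. Along a subsequence, $\Lambda_T\to\Lambda_\infty$ and $\nu_T'\to\nu$. The support $E$ of $\nu$ lies in $\mathcal A_\infty(\Lambda_\infty,c)$, and $\dim E\ge s$ by the mass distribution principle.

Fix a large $T$ in the subsequence, and write $\Lambda_\infty=g\Lambda_T$ with $g$ near $e$. For $B\in[-1,1]^{mn}$ we have $u_Bg=w(B)u_{\phi(B)}$, where $w(B)\in G^-$ is near $e$ and $\phi$ is $C^1$-close to the identity. Let $B\in E$ and $A=A_T+e^{-t}\phi(B)$. Then
$$g_tu_A\Lambda=w(B)^{-1}u_B\Lambda_\infty,$$
so by \eqref{stable} the orbit of $u_A\Lambda$ stays in $K_{c'}$ after time $t$. If $T$ is large enough, all of $\phi(E)$ is within $\eta$ of the support of $\nu'_T$. Then $A$ is within $\eta e^{-t}$ of $\mathcal A_T(\Lambda,c)$, and the orbit is in $K_{c'}$ before time $t$ as well. So $\mathcal A_\infty(\Lambda,c')$ contains a bi-Lipschitz image of $E$.
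\end{proof}

\begin{proof}[Proof of Proposition \ref{equal}]
Let $0<c''<c'<c\le2\kappa/\theta$. By \eqref{stable}, in any sufficiently small ball the $\eta e^{-T}$-neighborhood of $\mathcal A_\infty(\Lambda,c)$ has volume $\ll M_T(c')\ll e^{-\Delta(\theta c')T}$. So $\codim\mathcal A_\infty(\Lambda,c)\ge\Delta(\theta c')$. Since $\Bad^*_{m,n}(c)$ is a countable union of dilates of such sets, $D(\theta c)\ge\Delta(\theta c')$.

Conversely, the lattices $g_tu_A\Z^d$ are dense in $X$ (see \cite{KM}). So $K_c$ is covered by finitely many open sets $\{wu_A\Lambda_i\}$, where $w\in G^-$ is near $e$, $A\in(0,1)^{mn}$, and each $\Lambda_i$ is such a lattice. By \eqref{stable} and Corollary \ref{rate}, for some $i$ the set $\mathcal A_T(\Lambda_i,c')\cap[0,1)^{mn}$ has volume $\gg e^{-\Delta(\theta c)T}$ for arbitrarily large $T$. Lemma \ref{micro} gives $D(\theta c'')\le\Delta(\theta c)$. The first assertion follows from the continuity of $\Delta$.

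For the second, let $c$ be so small that all nonzero vectors of $\Z^m$ and $\Z^n$ have norm greater than $4\varrho$. Let $F_k$ be as in the proof of Corollary \ref{rate}, and put
$$f_k(g)=\int_{[0,1)^{mn}}F_k(gu_A\Z^d)\,dA,\qquad T=k\tau.$$
By periodicity in $A$, $f_k(e)$ is the volume of $\mathcal A_T(\Z^d,c)\cap[0,1)^{mn}$. We claim that for small $\delta$
\begin{equation}\label{torus}
|f_k(g)-f_k(e)|\ll T\delta+e^{-T/d}\qquad\text{if }\|g-e\|\le\delta.
\end{equation}
Indeed, for $|s|\le2$ write $u(s)g=wu_B$ with $w\in G^-$ and $\|w-e\|\ll\delta$. The factor $u_B$ is absorbed by periodicity. If a nonzero $\vv=(\p,\q)\in u_A\Z^d$ lies in $Q_T(c)\triangle w^{-1}Q_T(c)$, then $\|\p\|\le2\varrho$ and $\|\q\|>4\varrho$. So $w$ changes both $\|\p\|$ and $\|\q\|$ by factors $1+O(\delta)$. With $Y=\varrho e^{mT/d}$, there are two possibilities:
\begin{gather*}
\|\p\|^m\|\q\|^n=c(1+O(\delta))\ \text{ and }\ \|\q\|\le2Y,\qquad\text{or}\\
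\|\p\|^m\|\q\|^n\le2c\ \text{ and }\ \|\q\|=Y(1+O(\delta)).
\end{gather*}
For each integer $\q\ne0$ the vector $A\q$ is uniformly distributed modulo $\Z^m$. Summing over $\q$, the two possibilities have probability $O(T\delta)$ and $O(\delta+1/Y)$. This proves \eqref{torus}.

If $g$ is uniform in the $\delta$-ball, the law of $gu_A\Z^d$ has density $O(\delta^{-d^2})$. Since $\|F_{k+1}-\lambda F_k\|_1\ll2^{-k}$, the choice $\delta=2^{-k/(2d^2)}$ gives
$$|f_{k+1}(e)-\lambda f_k(e)|\ll\rho^k,\qquad\rho=2^{-1/(3d^2)}.$$
For small $c$ we have $\lambda>\rho$, so $f_k(e)=a\lambda^k+O(\rho^k)$ with $a\ge0$. If $a=0$, then \eqref{stable} implies $\codim\Bad_{m,n}(2c)\ge\tau^{-1}\log(1/\rho)$. For small $c$ this contradicts Schmidt's theorem \cite{S2}. So $a>0$, and Lemma \ref{micro} gives $\codim\Bad_{m,n}(c')\le\Delta(\theta c)$ for all $c'<c$. We conclude by the continuity of $\Delta$ and the inclusion $\Bad_{m,n}(c)\subset\Bad^*_{m,n}(c)$.
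\end{proof}

\section{Derivative estimates}\label{derivative}

\begin{prop}\label{cayley}
Let $1\le r\le\max(m,n)$. Then $G_k\in C^{r-1}([0,\infty))$, and $G_k^{(r-1)}$ has Lipschitz constant $O_r(k^r)$.
\end{prop}

\begin{proof}
Choose $r$ coordinates of $\R^d$, either all among those of $\p$ or all among those of $\q$. Below, $i$ and $j$ range over these coordinates, and $\GL_r(\R)$ acts on them. Put $Q=Q_{k\tau}(1/\theta)$. Its sections with $\p$ fixed, or with $\q$ fixed, are balls centered at $0$. So \eqref{L} and \eqref{volume} give
\begin{equation}\label{variation}
\int|v_j|\,d|\partial_i1_Q|\le L\vol Q\ll k.
\end{equation}
Let $f:\R^d\to[0,1]$ be a compactly supported mollification of $1_Q$. For $g\in\GL_r(\R)$ with $\det g=1/x>0$, put
$$\Phi(x)=\int_X\prod_{\vv\in\Lambda\smallsetminus\{0\}}(1-f(g\vv))\,d\mu(\Lambda).$$
This depends only on $x$, since $\SL_r(\R)$ preserves $\mu$. The set $g^{-1}Q$ is a $G$-translate of $x^{1/d}Q=Q_{k\tau}(x/\theta)$. So by \eqref{rogers}, $\Phi(x)\to G_k(x)$ as the scale of mollification tends to $0$. The number of lattice points in a bounded set belongs to $L^r(\mu)$ for $r<d$ (see \cite[\S3]{EMM}), so we may differentiate $r$ times under the integral.

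Apply the operator $\Omega=\det(\partial/\partial g_{ij})$. Cayley's identity (see \cite{CSS}) states that
$$\Omega(\det g)^s=s(s+1)\cdots(s+r-1)(\det g)^{s-1}.$$
It follows that $\Omega[\Phi(1/\det g)]=(-1)^rx^{r+1}\Phi^{(r)}(x)$. Indeed, this holds for polynomials $\Phi$, and both sides depend only on the $r$-jet of $\Phi$.

On functions of the vectors $g\vv$, the operator $\partial/\partial g_{ij}$ acts as $\sum_\vv v_j\,\partial/\partial(g\vv)_i$. These operators commute, so the Cauchy--Binet formula applies to their determinant. After multiplication by $\det g$ it gives
$$x^r\Phi^{(r)}(x)=\int_X\sum_{\{\vv_1,\dots,\vv_r\}\subset\Lambda}\det\big((g\vv_a)_j\big)\det\big(\partial_if(g\vv_a)\big)\prod_{\vv\ne0,\vv_1,\dots,\vv_r}(1-f(g\vv))\,d\mu.$$
Only linearly independent tuples contribute. Bound the product by $1$, expand both determinants, and use \eqref{rogers}. The substitution $\vv_a\mapsto g\vv_a$ produces a factor $x^r$, so
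$$|\Phi^{(r)}(x)|\le r!\,\Big(\max_{i,j}\int|v_j\,\partial_if|\Big)^r.$$
For fine mollifications this is $O_r(k^r)$ by \eqref{variation}. The Arzel\`a--Ascoli theorem and the continuity of $G_k$ at $0$ finish the proof.
\end{proof}

We can now prove the first two theorems.

\begin{proof}[Proof of Theorem \ref{smooth}]
The last assertion is contained in Proposition \ref{equal}. Let $1\le r\le\max(m,n)$. As $G_k$ is nonincreasing, the Landau--Kolmogorov inequality on $[x,\infty)$ and Proposition \ref{cayley} give
$$|G_k^{(j)}(x)|\ll_rk^jG_k(x)^{1-j/r}\qquad(j\le r),$$
where derivatives of order $r$ are understood almost everywhere. Hence $|(\log G_k)^{(r)}|\ll_rk^r/G_k$. By Corollary \ref{rate} there is $C_1$ such that $\lambda\ge2^{-C_1x}$ on $[0,x]$. On that interval, therefore,
\begin{equation}\label{twobounds}
|\Delta_{k+1}-\Delta_k|\ll2^{-k(1-C_1x)},\qquad|\Delta_k^{(r)}|\ll_rk^r2^{C_1xk}.
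\end{equation}
For $0<s<r$, the interpolation inequality for H\"older norms yields
\begin{equation}\label{holder}
\|\Delta_{k+1}-\Delta_k\|_{C^s([0,x])}\ll_{r,s,x}k^r\,2^{-k(1-s/r-C_1x)}.
\end{equation}
This is summable when $s<(1-C_1x)r$, so $\Delta_k\to\Delta=D$ in $C^s([0,x])$. Take $r=\max(m,n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Decrease $\kappa$ so that $C_1\kappa\le1/5$ and $\kappa\le1/2$. By \eqref{holder} with $r=2$, $s=1$, we have $D\in C^1([0,\kappa])$ and $|D'-\Delta_k'|\ll2^{-k/4}$ there.

The set $Q_T(c)$ is symmetric and star-shaped, and $d\ge3$. Count the pairs $\pm\vv$ of primitive vectors in it, using \eqref{rogers} for $r=1,2$. The Bonferroni inequalities and \eqref{volume} give
$$G_k(x)=1-\Big(k\tau+\frac d{mn}\Big)x+O(k^2x^2).$$
So $\Delta_k'(0)=1$ for all $k$, and $D'(0)=1$. By \eqref{twobounds},
$$|D'(x)-1|\ll2^{-k/4}+xk^22^{C_1xk}.$$
Taking $k=\lceil4\log_2(1/x)\rceil$ gives $|D'(x)-1|\ll x\log^2(1/x)$.

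Now let $\max(m,n)\ge3$. The case $r=3$ of \eqref{twobounds} and \eqref{holder} gives $\|D\|_{C^{9/4}([0,\kappa])}\ll1$. We use the following consequence of Schmidt's estimate \cite[Theorem 4]{S1}. There is an absolute $\gamma>0$ such that every symmetric Borel set $Q\subset\R^d$ with $\vol Q\le\gamma d$ satisfies
$$\mu\{\Lambda:\Lambda\cap Q\subset\{0\}\}=e^{-\vol Q/2}\big(1+O(e^{-\gamma d})\big).$$
For large $d$, apply it with $k=\lfloor\gamma d/(10\tau)\rfloor$. By \eqref{volume}, $\Delta_k(x)=\zeta(d)x+O(e^{-\gamma d})$ on $[0,\kappa]$. Also $|D-\Delta_k|\ll(2/3)^k$ and $\zeta(d)=1+O(2^{-d})$. So $|D(x)-x|\ll e^{-\gamma'd}$ on $[0,\kappa]$, with $\gamma'>0$ absolute; for bounded $d$ this is trivial. Interpolating with the $C^{9/4}$ bound, we get $|D''|\ll e^{-\gamma'd/9}$ on $[0,\kappa]$. Integrate from $0$, and decrease $\kappa$ so that $\kappa\le\gamma'/9$.

All constants depend only on $L$, which equals $1$ for supremum and Euclidean norms.
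\end{proof}

\section{One-dimensional estimates}\label{onedim}

In this section we prove Theorem \ref{one}. By Proposition \ref{equal} we may work with $\Bad^*=\Bad^*_{1,1}$. Put $b=t-1$. For an irrational $[0;a_1,a_2,\dots]$ let $\xi_i=[0;a_{i+1},\dots]$ and $\eta_i=[0;a_{i-1},\dots,a_1]$. By the theorems of Legendre and Perron, for $c\le1/2$ this number lies in $\Bad^*(c)$ if and only if $a_i+\xi_i+\eta_i\le1/c$ for all large $i$. For $c=1/t$ this says that eventually $a_i\le b$, and $\xi_i+\eta_i\le1$ whenever $a_i=b$.

For a word $w$ in the letters $1,\dots,b$, let $\tilde w$ be its reversal and $|w|$ its continuant. The numbers whose expansion begins with $w$ fill an interval of length between $\frac12|w|^{-2}$ and $|w|^{-2}$. We have $|\tilde w|=|w|$ and $|w||w'|\le|ww'|\le2|w||w'|$. For $r>2$, the sum $\sum_w|w|^{-r}$ is bounded independently of $b$.

Because $1-[0;1,a,\dots]=[0;a+1,\dots]$, the sign of $\xi_i+\eta_i-1$ at a letter $a_i=b$ is decided by a subword around it, which we call its \emph{window}. Up to reversal, a window has one of the forms
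$$\begin{array}{ll}
(e,b,e'),&e=e'=1\text{ or }e,e'\ge2;\\
(a,1,b,e),&e\ge2,\ e\ne a+1;\\
(e,\tilde v,a,1,b,a+1,v,e'),&e\ne e'.
\end{array}$$
Here $a,e,e'$ are letters and $v$ is a word, possibly empty. A window is \emph{good} if it forces $\xi_i+\eta_i<1$, and \emph{bad} if it forces the opposite inequality. In the third form, exchanging $e$ and $e'$ exchanges good and bad. For $i\ge3$, the only other possibility is that the comparison reaches the beginning of the sequence. The sequence then begins with $(\tilde v,a,1,b,a+1,v)$ or its reversal, and we count this prefix as an \emph{undecided} window.

Let $\mathcal C$ be the set of words which are covered by subwords of these four forms or their reversals.

\begin{lem}\label{covered}
For large $b$ we have $\sum_{w\in\mathcal C}|w|^{-1.6}<\infty$.
\end{lem}

\begin{proof}
From the list above, $\sum_z|z|^{-1.1}\ll b^{-1.1}$, the sum being over all windows $z$. For $w=(a_1,\dots,a_\ell)\in\mathcal C$, give position $i$ the weight $\log(|a_1\dots a_i|/|a_1\dots a_{i-1}|)\ge0$. A subword $y$ then has weight between $\log|y|$ and $\log(2|y|)$. A minimal cover by windows splits into two families, each consisting of disjoint windows. One of them carries at least half of the weight. So $w=y_0z_1y_1\cdots z_jy_j$ with windows $z_i$ and $\prod|y_i|\le\prod(2|z_i|)$. Hence
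$$|w|^{-1.6}\le\prod_{i=0}^j|y_i|^{-2.1}\prod_{i=1}^j\sqrt2\,|z_i|^{-1.1}.$$
The sum over all $y_i,z_i$ is at most $C(Cb^{-1.1})^j$ with $C$ absolute. This is summable in $j$ for large $b$.
\end{proof}

The \emph{exponent} of a set of words is the infimum of those $r\ge0$ for which $\sum|w|^{-2r}$ converges. If the set is closed under concatenation, its infinite concatenations form a set of dimension at least the exponent. Indeed, for $r$ below the exponent, the sum restricted to words of a suitable fixed length is arbitrarily large. The Cantor set generated by these words then has dimension at least $r$.

\begin{proof}[Proof of Theorem \ref{one}]
Call a word \emph{safe} if each letter $b$ in it has a good window inside the word. The set $\mathcal S$ of safe words is closed under reversal and concatenation. Cutting wherever no window is split shows that $\mathcal S$ is freely generated by a set $\mathcal W\subset\{1,\dots,b-1\}\cup\mathcal C$. Let $s$ be the exponent of $\mathcal S$.

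We claim that $s=\dim\Bad^*(1/t)$ for large $t$. The remark above gives $s\le\dim\Bad^*(1/t)$. Conversely, a late tail of the expansion of a number in $\Bad^*(1/t)$ has letters at most $b$ and no bad windows. Prefix it by $1,1$, and consider the gaps between letters which split no window. If there are infinitely many, some tail has arbitrarily long prefixes in $\mathcal S$. Otherwise all late letters are covered by windows, so some tail has arbitrarily long prefixes in $\mathcal C$. The Hausdorff--Cantelli lemma and Lemma \ref{covered} give $\dim\Bad^*(1/t)\le\max(s,0.8)$. By \cite{Ku}, $0.8<\dim\Bad^*(1/t)<1$ for large $t$, and the claim follows.

Put $Z_k(r)=\sum_{w\in\mathcal W^k}|w|^{-2r}$. This is submultiplicative in $k$, and it is finite for $r\ge0.8$ by Lemma \ref{covered}. So $\lim_k\frac1k\log Z_k(r)=\inf_k\frac1k\log Z_k(r)$ is a finite convex function of $r\ge0.8$. It is nonnegative for $r<s$ and Lipschitz near $s$. Thus there is $C$ with
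\begin{equation}\label{pressure}
Z_k(s+h)\ge e^{-Chk}\qquad(0\le h\le1,\ k\ge1).
\end{equation}

Choose $s'<s$ and $\gamma$ with $4s-2s'<\gamma<2\alpha$. For arbitrarily large $Y$ there are at least $Y^{2s'}$ safe words $v$ with $Y\le|v|<2Y$. For each of them form the bad window
$$z(v)=(e,\tilde v,2,1,b,3,v,e'),\qquad\{e,e'\}=\{1,2\}.$$
At its central letter, the expansions of $\xi_i$ and $1-\eta_i$ both begin with $(3,v)$, so $\xi_i+\eta_i\le1+Y^{-2}$. Every other letter $b$ of $z(v)$ has a good window. Let $\mathcal S'$ be generated by $\mathcal W$ and these words $z(v)$. Its infinite concatenations lie in $\Bad^*(1/(t+Y^{-2}))$. It is freely generated, since the factors $z(v)$ in a product are exactly its bad windows.

Set $h=Y^{-\gamma}$. Inserting $z(v)$ into a word multiplies the continuant by at most $4|z(v)|\ll_bY^2$. Given a word in $\mathcal W^k$, insert at most one word $z(v)$ after each of its $k$ factors. The resulting words are distinct, so
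$$\sum_{w\in\mathcal S'}|w|^{-2(s+h)}\ge Z_k(s+h)(1+\delta)^k,\qquad\delta=\sum_v(4|z(v)|)^{-2(s+h)}\gg_bY^{2s'-4s}.$$
For large $Y$ we have $1+\delta>e^{Ch}$, so the series diverges by \eqref{pressure}. Therefore
$$\dim\Bad^*\big(1/(t+Y^{-2})\big)\ge\dim\Bad^*(1/t)+Y^{-\gamma}$$
for arbitrarily large $Y$. Since $\gamma<2\alpha$, the theorem follows.
\end{proof}

\end{document}
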